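# A sharp criterion for solitary Rossby waves in meridionally unbounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solitary waves of the quasi-geostrophic equation are considered on the whole plane, on a prescribed smooth zonal flow $U(y)$. For all but countably many $\beta$ and almost every speed $c$, we prove that arbitrarily small solitary waves exist if and only if $c$ lies in the range of $U$ and outside the Rossby wave continuum. The waves are exact, exponentially localized solutions with a cat's eye along each critical latitude, and they can be arbitrarily long. Their potential vorticity is Hölder continuous with exponent $1/2$, and this exponent is optimal. The nonexistence results are fully nonlinear and cover mean flows with a kink. Thus the impossibility of solitary Rossby waves, predicted formally by Gottwald and Pelinovsky, holds in the absence of critical layers but fails in their presence.

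## 1. Introduction

Long-lived localized disturbances travel along the jets of planetary atmospheres and oceans. Their simplest model is the quasi-geostrophic, or Charney–Hasegawa–Mima, equation [1, 2]
$$
q_t+J(\psi,q)=0,\qquad q=\nabla^2\psi+\beta y-F\psi,\qquad (x,y)\in\mathbb R^2. \tag{1}
$$
Here $q$ is the potential vorticity, $(u,v)=(-\psi_y,\psi_x)$ is the velocity, $J(a,b)=a_xb_y-a_yb_x$, and $F>0$ is the inverse square of the deformation radius. We study travelling waves on a zonal mean flow,
$$
\psi=-\int_0^yU(y')\,dy'+\varphi(x-ct,y).
$$
Except in Section 4.1, $U$ is smooth and $|U'|+|U''|+|U'''|\le Ce^{-b|y|}$ for some $b>0$. Its limits at $\pm\infty$ are denoted by $U_\pm$. The phase speeds of linear Rossby waves on these limiting currents fill the *continuum* $\Sigma$, the smallest closed interval containing $-\beta/F$, $U_-$ and $U_+$.

Our aim is to decide which mean flows carry small solitary waves, and at which speeds. Korteweg–de Vries (KdV) equations for such waves were derived formally by Redekopp [3], and nonlinear critical layers were treated by matched asymptotics in [3, 4, 5]. Gottwald and Pelinovsky [6] considered the unbounded domain with $U+\beta/F>0$ and $c<-\beta/F$. They proved that smooth flows have no trapped long-wave modes. For flows with a kink they argued, by formal expansions and numerical evaluation of coefficients, that the amplitude equation is linear, and they concluded that small solitary waves are impossible. The modons of [7] do not contradict this, since their amplitude is finite. That a steady vortex should avoid the linear phase speeds is a standard physical principle [8].

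Rigorous work has concentrated on $F=0$. Hamel and Nadirashvili [9] proved a Liouville theorem for planar Euler flows without stagnation. Constantin, Lin and Zhu [10] classified the speeds of $\beta$-plane waves with $C^2$ velocity in channels. Regularity thresholds for waves near Couette flow were found in [11, 12]. Localized Euler waves in channels were constructed near Couette flow in [13] and for piecewise constant vorticity in [14]. We know of no earlier construction of small solitary waves on a general prescribed jet of (1).

We show that, apart from a null set of speeds and a countable set of $\beta$,
$$
\text{arbitrarily small solitary waves with speed $c$ exist}\iff c\in U(\mathbb R)\setminus\Sigma .
$$
The main step is existence (Theorem 1), which needs no symmetry of $U$ and no neutral mode. The converse holds at finite amplitude. Outside $\Sigma$, a solitary wave must reach the speed of the fluid (Theorem 2), and inside $\Sigma$ there is no solitary wave of any size (Theorem 3). Moreover, small waves cannot be smoother than those we construct (Theorem 4).

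Section 2 contains the linear theory. The waves are constructed in Section 3, and the nonexistence results are proved in Section 4. Section 5 discusses the consequences and limitations.

## 2. Linear theory

In the moving frame we put
$$
\gamma=\beta+Fc,\qquad \Psi_0(y)=\int_0^y(c-U)\,dy',\qquad \Psi=\Psi_0+\varphi,\qquad \Omega=\nabla^2\Psi+\gamma y .
$$
Since $\Omega=q+F\Psi$, equation (1) becomes
$$
\nabla\cdot(\Omega\nabla^\perp\Psi)=0, \tag{2}
$$
which we understand in the sense of distributions.

A *solitary wave* is a nonzero solution $\varphi\in C^2\cap H^2(\mathbb R^2)$ whose derivatives of order at most two are $O(e^{-\mu|x|})$ for some $\mu>0$ and tend to zero uniformly as $|y|\to\infty$. We say that *small solitary waves exist* at speed $c$ if $\|\varphi\|_{C^2}$ can be taken arbitrarily small.

For the mean flow, $\Omega$ equals $Q(y):=\gamma y-U'(y)$. Wherever $\Psi_y\ne0$, the pair $(x,\Psi)$ is a system of coordinates in which (2) reads $\partial_x\Omega=0$. Suppose that a streamline of a solitary wave comes from the latitude $s$ at $x=-\infty$, with $\Psi_y\neq0$ along it. Then on this streamline
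$$
\varphi=\Psi_0(s)-\Psi_0(y),\qquad \nabla^2\varphi=Q(s)-Q(y). \tag{3}
$$
Linearization gives the Rayleigh–Kuo equation $\nabla^2\varphi=V\varphi$, with
$$
V=\frac{Q'}{\Psi_0'}=\frac{U''-\gamma}{U-c},\qquad V_\pm:=V(\pm\infty)=\frac{\gamma}{c-U_\pm}.
$$

We call $c$ *regular* if $c\notin\{-\beta/F,U_-,U_+\}$ and $U'\ne0$ wherever $U=c$. There are then finitely many critical latitudes $y_1<\dots<y_m$, at which $U=c$. For regular $c$, both $V_\pm$ are positive if and only if $c\notin\Sigma$. We call $c$ *nondegenerate* if $\phi''=V\phi$ has no nonzero solution in $H_0^1(y_j,y_{j+1})$ for any $j$.

Let $c\in U(\mathbb R)\setminus\Sigma$ be regular, and let $V_*=\min V_\pm>0$. The potential $V$ has at worst simple poles, and $H^{3/4}(\mathbb R)\subset C^{1/4}$. Hence
$$
\langle B\phi,\chi\rangle:={\rm p.v.}\int V\phi\chi\,dy
$$
is a bounded symmetric form on $H^{3/4}(\mathbb R)$. Put $H=-\partial_y^2+B:H^1\to H^{-1}$, and let $\delta_j$ be the Dirac mass at $y_j$. Let $H_D$ be the self-adjoint operator given by the form of $H$ on
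$$
H^1_D=\{\phi\in H^1(\mathbb R):\ \phi(y_j)=0\text{ for all }j\}.
$$

The first lemma collects the spectral facts that we need.

**Lemma 1.** *Let $c\in U(\mathbb R)\setminus\Sigma$ be regular.*

1. *The spectra of $H_D$ and of $H+\sum\alpha_j\delta_j$, with $\alpha_j\in\mathbb R$, are bounded below and are discrete below $V_*$.*
2. *If $c$ is nondegenerate, then $H_D$ has no spectrum in $[0,\lambda_*)$ for some $\lambda_*\in(0,V_*]$.*
3. *If $\phi\in H^1_D$, $\lambda\le0$ and $(H-\lambda)\phi=0$ in $H^{-1}(\mathbb R)$, then $\phi=0$.*

*Proof.* The forms are compact perturbations, on $H^1$, of the form with the step potential $V_\pm$. This gives the first claim.

Put $W=U-c$. As in [6, Lemma 2], test functions supported away from the $y_j$ satisfy
$$
\int(\phi'^2+V\phi^2)\,dy=\int\Big(W^2\big[(\phi/W)'\big]^2-\frac{\gamma}{W}\phi^2\Big)dy. \tag{4}
$$
On $(-\infty,y_1)$ and $(y_m,\infty)$, the function $-\gamma/W$ has a positive lower bound. So $H_D$ is strictly positive on these intervals, and the second claim follows.

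In the third claim, Hardy's inequality gives $V\phi\in L^2$, so $\phi\in C^1$. Positivity gives $\phi=0$ on $(y_m,\infty)$. If $\phi$ vanishes for $y\ge y_0$, then $|\phi''(y)|\le C\max_{[y,y_0]}|\phi'|$ for $y$ slightly below $y_0$, whether or not $y_0$ is critical. Hence $\phi$ also vanishes slightly below $y_0$, and therefore everywhere. ∎

The next lemma shows that our conditions on $c$ are generic. Note that $Q'(y_j)=(\beta+FU-U'')(y_j)$ is the mean gradient of potential vorticity.

**Lemma 2.** *Fix $U$ and $F$. For all but countably many $\beta$, almost every $c$ is regular and nondegenerate and satisfies $Q'(y_j)\neq0$ for all $j$.*

*Proof.* By Sard's theorem, the regular values of $U$ other than $U_\pm$ form an open set of full measure. On each of its components the $y_j$ depend smoothly on $c$.

Let $\lambda_{j,n}(c,\gamma)$ be the $n$th Dirichlet eigenvalue of $-\partial_y^2+V$ on $(y_j,y_{j+1})$. It is continuous, by rescaling the interval and using Hardy's inequality. It is strictly monotone in $\gamma$, because $W$ has one sign on the interval. For fixed $j,n$, the measurable sets $\{c:\lambda_{j,n}(c,\beta+Fc)=0\}$ are thus disjoint for different $\beta$, and only countably many have positive measure. The same argument applies to the sets $\{c:\beta+Fc=U''(y_j(c))\}$. ∎

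**Remark 1.** Take $\beta=F=1/2$, $U=1+4\,{\rm sech}^2y$ and $c=3$. Then $\Sigma=[-1,1]$ and $V=1-6\,{\rm sech}^2y$. On the line, $-\partial_y^2+V$ has the eigenvalues $-3$ and $0$, so the second Dirichlet eigenvalue on $(y_1,y_2)$ is positive. The first is negative, by (4) with $\phi=W$. Hence $c=3$ and all nearby speeds are regular and nondegenerate. This jet satisfies the assumptions $\beta,F,U_\pm>0$ and $U+\beta/F>0$ of [6].

## 3. Construction of solitary Rossby waves

In this section $c\in U(\mathbb R)\setminus\Sigma$ is regular and nondegenerate, and $\sigma_j={\rm sgn}\,U'(y_j)$.

The mean flow determines $\Omega$ on open streamlines but leaves it free inside a cat's eye. A thin eye acts on the outer flow as a vortex sheet. We prescribe the wave profile, compute the sheets that sustain it, and recover the vorticity in the eyes by Abel inversion. This inverse viewpoint is that of Bernstein, Greene and Kruskal [15] for plasma waves. The principal value and the sheet approximation are familiar from formal theories of critical layers [4, 16].

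Two difficulties remain: (3) is singular at the eyes, and the jet supports oscillatory modes into which the wave could radiate. We handle the second by adjusting finitely many parameters in the vorticity of the eyes.

### 3.1. The reduced equation

We first solve the problem with vortex sheets.

**Lemma 3.** *Let $\mu>0$ be sufficiently small, with $4\mu^2<\lambda_*$, and put $S(x)={\rm sech}^2(\mu x/2)$. There are*

- *a smooth even function $A=S\,(1+O(\mu^2))$, with $A'<0$ for $x>0$,*
- *compactly supported functions $g_j\in C^1[0,\infty)$, with $g_j(0)=0$,*
- *a function $\varphi_0$, even and smooth in $x$, with $\|\varphi_0(x,\cdot)\|_{H^1}\le Ce^{-\mu|x|}$,*

*such that*
$$
-\partial_x^2\varphi_0+H\varphi_0+\sum_j\sigma_jg_j(A(x))\,\delta_j=0,\qquad \varphi_0(x,y_j)=\sigma_jA(x). \tag{5}
$$
*Moreover, $\varphi_0=S(x)\Phi_0(y)+O(\mu^2)$ uniformly. Here $\Phi_0\in H^1$ solves $\Phi_0''=V\Phi_0$ away from the $y_j$, and $\Phi_0(y_j)=\sigma_j$.*

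*Proof.* Choose $\xi\in C_c^\infty$ with $\xi(y_j)=\sigma_j$. For $\lambda$ outside the spectrum of $H_D$, set
$$
\Phi(\lambda)=\xi-(H_D-\lambda)^{-1}(H-\lambda)\xi\in H^1,
$$
where $(H-\lambda)\xi$ is regarded as a functional on $H^1_D$. Then $\Phi(\lambda)$ equals $\sigma_j$ at $y_j$, and $(H-\lambda)\Phi(\lambda)$ annihilates $H_D^1$. Hence there are scalars $D_j(\lambda)$ with
$$
(H-\lambda)\Phi(\lambda)=-\sum_j\sigma_jD_j(\lambda)\delta_j .
$$

Let $-k_1^2,\dots,-k_N^2$ be the distinct negative eigenvalues of $H_D$, and put $P(k)=\prod_n(1-k^2/k_n^2)$. The resolvent has simple poles, so $P(k)\Phi(-k^2)$ and $P(k)D_j(-k^2)$ are analytic for $|{\rm Im}\,k|<2\mu$. By coercivity for large $|{\rm Re}\,k|$, they grow at most polynomially. Define $A$, $\varphi_0$ and $d_j$ through their Fourier transforms in $x$:
$$
\hat A=P\hat S,\qquad \hat\varphi_0=P\hat S\,\Phi(-k^2),\qquad \hat d_j=P\hat S\,D_j(-k^2),\qquad \hat S=\frac{4\pi k}{\mu^2\sinh(\pi k/\mu)} .
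$$
Then (5) holds with $d_j(x)$ in place of $g_j(A(x))$. Since $P(k)\Phi(-k^2)=\Phi(0)+O(k^2)$ near $k=0$, the last assertion holds with $\Phi_0=\Phi(0)$.

The identities $S''=\mu^2(S-\frac32S^2)$ and $S'^2=\mu^2S^2(1-S)$ show that $A=S+\mu^2p_\mu(S)$. Here $p_\mu$ is a polynomial with bounded coefficients and $p_\mu(0)=0$. For small $\mu$, this gives the stated properties of $A$, and also $A''(0)<0$.

Now shift the Fourier contour to ${\rm Im}\,k=3\mu/2$, crossing only the simple pole at $i\mu$. This gives the bound on $\varphi_0$. It also gives, as $x\to+\infty$,
$$
A=ae^{-\mu x}+O(e^{-3\mu x/2}),\qquad d_j=aD_j(\mu^2)e^{-\mu x}+O(e^{-3\mu x/2}),
$$
where $a=4P(i\mu)>0$. Both expansions may be differentiated.

Define $g_j$ by $g_j(A(x))=d_j(x)$ and $g_j(0)=0$. Its derivative $d_j'/A'$ tends to $D_j(\mu^2)$ as $x\to\infty$ and to $d_j''(0)/A''(0)$ as $x\to0$. Thus $g_j\in C^1[0,A(0)]$, and we extend it to a compactly supported $C^1$ function. ∎

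Fix such a $\mu$. The linearization of (5) is
$$
Tw=-w_{xx}+Hw+\sum_jg_j'(A(x))\,w(x,y_j)\,\delta_j .
$$
Put $H_\infty=H+\sum g_j'(0)\delta_j$. Choose $\nu\in(\mu,17\mu/16)$ with $\nu^2$ outside the spectrum of $H_\infty$, and let $e_\nu=\cosh\nu x$. We work in the following spaces of functions even in $x$:
$$
\mathcal X=e_\nu^{-1}H^{5/4}(\mathbb R^2),\qquad \mathcal Y=e_\nu^{-1}L^2\big(\mathbb R_x;H^{-3/4}(\mathbb R_y)\big).
$$
The operator $T$ is not onto. The next lemma shows that finitely many changes of the $g_j$ make up for this.

**Lemma 4.** *There are a finite-dimensional space $\mathcal R\subset C_c^\infty(0,A(0))^m$ and a bounded linear map $\mathcal Y\ni f\mapsto(w,r)\in\mathcal X\times\mathcal R$ such that*
$$
Tw+\sum_j\sigma_jr_j(A(x))\,\delta_j=f. \tag{6}
$$

*Proof.* Let $\mathcal X_{\pm1}$ be the even elements of $e_\nu^{-1}H^{\pm1}(\mathbb R^2)$. We first show that $T:\mathcal X_1\to\mathcal X_{-1}$ is Fredholm.

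Split $T_\infty=-\partial_x^2+H_\infty$ using the spectral projections of $H_\infty$. We have
$$
\iint(\tilde w/e_\nu)_x(e_\nu\tilde w)_x=\iint\big(\tilde w_x^2-\nu^2\tanh^2(\nu x)\,\tilde w^2\big). \tag{7}
$$
So on the spectral subspace above $\nu^2$, the form of $e_\nu T_\infty e_\nu^{-1}$ is coercive in $H^1$, and $T_\infty$ is invertible by the Lax–Milgram lemma.

The rest of the spectrum consists of finitely many eigenvalues $\lambda<\nu^2$. For each of them $T_\infty$ acts as $-\partial_x^2+\lambda$. By the Paley–Wiener theorem this operator is injective, and its range in the even weighted space is given by the single condition $\hat f(i\sqrt\lambda)=0$. Hence $T_\infty$ is Fredholm. The difference $T-T_\infty$ is compact, because $g_j'(A)-g_j'(0)\to0$ at infinity and traces of $H^1$ functions are locally compact in $L^2$.

Next, let $\chi\in e_\nu H^1(\mathbb R^2)$ be even, and suppose that it annihilates the range of $T$ and all the sources $r_j(A)\delta_j$ with $r_j\in C_c^\infty(0,A(0))$. Since $A$ is strictly monotone for $x>0$, we get $\chi(\cdot,y_j)=0$ for all $j$. Therefore
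$$
-\chi_{xx}+H\chi=0,\qquad \chi(x,\cdot)\in H^1_D. \tag{8}
$$
In particular $-\chi_{xx}+H_D\chi=0$. The component of $\chi$ in the positive spectral subspace of $H_D$ vanishes, by (7) and $\nu^2<\lambda_*$. Thus
$$
\chi=\sum_n\cos(k_nx)\,\phi_n(y),\qquad\phi_n\in H^1_D.
$$
Now (8) gives $(H+k_n^2)\phi_n=0$ in $H^{-1}(\mathbb R)$, and Lemma 1 yields $\chi=0$.

The range of $T$ is closed and has finite codimension. Hence finitely many of these sources complement it, and (6) has a bounded solution operator $\mathcal X_{-1}\to\mathcal X_1\times\mathcal R$.

Finally, let $f\in\mathcal Y$. Then (6) expresses $(1-\nabla^2)(e_\nu w)$ as a sum of terms bounded in $L^2_xH_y^{-3/4}\subset H^{-3/4}(\mathbb R^2)$. Therefore $\|w\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$. ∎

### 3.2. The cat's eyes

Near $y_j$, introduce the smooth increasing coordinate $z=z_j(y)$ defined by
$$
\Psi_0(y)-\Psi_0(y_j)=-\sigma_jz^2 .
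$$
Let $I_j=\{|z_j|<z_0\}$. By Lemma 3, we can fix $z_0$ so small that the $I_j$ are disjoint and $\sigma_j\varphi_0\ge A/2$ on $\mathbb R\times I_j$.

Consider a small $\varphi$ such that $p:=\sigma_j\varphi>0$ on $I_j$. There $\Psi-\Psi_0(y_j)=\sigma_j(p-z^2)$, and the eye is the set $z^2<p$. We define the upstream latitude $s=s(y,\varphi)$ on $I_j$ by
$$
z_j(s)=\zeta:={\rm sgn}(z)\sqrt{(z^2-p)_+}.
$$
Outside the $I_j$, we let $s$ be the solution of $\Psi_0(s)=\Psi_0(y)+\varphi$ close to $y$. The two definitions agree near $\partial I_j$.

For $r\in\mathcal R$, put $\tilde g_j=g_j+r_j$ and
$$
G_j(t)=\frac1\pi\int_0^t\frac{\tilde g_j'(a)}{\sqrt{t-a}}\,da .
$$
Then $G_j(0)=0$. Direct estimation and Fubini's theorem give
$$
|G_j(t)-G_j(t')|\le C\|\tilde g_j'\|_\infty|t-t'|^{1/2},\qquad \int_{\mathbb R}G_j\big((a-t^2)_+\big)\,dt=\tilde g_j(a). \tag{9}
$$
We shall solve
$$
\nabla^2\varphi=N(y,\varphi):=Q(s)-Q(y)+\sum_j\mathbf 1_{I_j}(y)\,\sigma_jz_j'(y_j)\,\epsilon\,G_j\Big(\frac{(p-z^2)_+}{\epsilon^2}\Big). \tag{10}
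$$

The following estimate justifies the sheet approximation. The variable $x$ is frozen in it.

**Lemma 5.** *Let $K>0$. Suppose that $\|\tilde g_j'\|_\infty\le K$, that $\|\phi\|_{C^{1/4}}+\|\phi\|_{L^2}\le K\rho^2$, and that $\sigma_j\phi>0$ on each $I_j$. If $\rho$ is sufficiently small, then uniformly in $\epsilon>0$,*
$$
\Big\|N(\cdot,\phi)-B\phi-\epsilon^2\sum_j\sigma_j\tilde g_j\big(\epsilon^{-2}\sigma_j\phi(y_j)\big)\delta_j\Big\|_{H^{-3/4}}\le C_K\,\rho^{17/8}.
$$

*Proof.* Test against $\chi$ with $\|\chi\|_{H^{3/4}}\le1$. Outside the $I_j$, Taylor's formula gives $|N-V\phi|\le C\phi^2$, which contributes $O(\rho^4)$.

On $I_j$ we use the variable $z$, which does not change the principal value. The function $\tilde\chi=\chi\,dy/dz$ is bounded in $C^{1/4}$. Write $\tilde Q(z)=Q(y)$. Then $V\phi=-\tilde Q'(z)p/(2z)$, and so
$$
Q(s)-Q(y)-V\phi=\tilde Q'(0)\,E(z,p)+E_1,\qquad E(z,p)=\zeta-z+\frac p{2z}.
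$$
Since $|\zeta-z|\le\min(\sqrt p,\,p/|z|)$, Taylor's formula gives
$$
|E|\le C\min\Big(\frac{\rho^2}{|z|},\frac{\rho^4}{|z|^3}\Big),\qquad |E_1|\le C\big(|\zeta-z|^2+|zE|\big)\le C\min\Big(\rho^2,\frac{\rho^4}{z^2}\Big).
$$
Thus $E_1$ contributes $O(\rho^3)$. Replacing $\tilde\chi(z)$ by $\tilde\chi(0)$ in the term with $E$ costs $O(\rho^{9/4})$.

Next we replace $p(z)$ by $p(0)$, using $|p(z)-p(0)|\le C\rho^2|z|^{1/4}$. Let $L=2\sqrt K$.

- For $|z|\le L\rho$, the change in $E$ is at most $C\rho|z|^{1/8}+C\rho^2|z|^{-3/4}$. Its integral is $O(\rho^{17/8})$.
- For $|z|\ge L\rho$, we have $|\partial_pE|\le C\rho^2|z|^{-3}$. The integrated change is $O(\rho^{9/4})$.

The remaining function $E(z,p(0))$ is odd in $z$, so its principal value vanishes.

The last term of (10) is supported in $|z|\le L\rho$ and is $O(\rho)$, by (9). Freezing $\tilde\chi$ at $z=0$ costs $O(\rho^{9/4})$. Freezing $p$ costs $O(\rho^{17/8})$, because $\epsilon G_j(\cdot/\epsilon^2)$ has the same $C^{1/2}$ seminorm as $G_j$. By (9), what remains is exactly $\epsilon^2\sigma_j\tilde g_j(p(0)/\epsilon^2)\chi(y_j)$. ∎

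### 3.3. Exact solitary waves

We can now prove the main existence result.

**Theorem 1.** *Let $c\in U(\mathbb R)\setminus\Sigma$ be regular and nondegenerate, and let $\mu>0$ be sufficiently small. For every sufficiently small $\epsilon>0$, the flow $U$ carries a solitary wave $\varphi_\epsilon\in C^{2,1/2}(\mathbb R^2)$ with speed $c$. The wave is even in $x$, decays exponentially in all directions, and has a cat's eye along each critical latitude. As $\epsilon\to0$,*
$$
\|\varphi_\epsilon\|_{C^{2,\theta}}\to0\quad(0<\theta<\tfrac12),\qquad \epsilon^{-2}\varphi_\epsilon\to\varphi_0={\rm sech}^2(\mu x/2)\,\Phi_0(y)+O(\mu^2)\quad\text{uniformly.}
$$

*Proof.* We seek $\varphi=\epsilon^2(\varphi_0+w)$, with $(w,r)$ in the closed ball of radius $\alpha$ in $\mathcal X\times\mathcal R$. Write $w_j=w(\cdot,y_j)$. The Sobolev and trace theorems give
$$
\sup_xe^{\nu|x|}\big(\|w(x,\cdot)\|_{C^{1/4}}+\|w(x,\cdot)\|_{L^2}\big)+\|e_\nu w_j\|_{L^2}\le C\alpha .
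$$
Since $\nu>\mu$, for small $\alpha$ we have $\sigma_j(\varphi_0+w)\ge A/4$ on $\mathbb R\times I_j$. So $N$ is defined on the whole ball.

Lemma 5 applies for each $x$, with $\rho=\epsilon e^{-\mu|x|/2}$. It shows that
$$
\mathcal E:=\epsilon^{-2}\big(N(y,\varphi)-B\varphi\big)-\sum_j\sigma_j\tilde g_j(A+\sigma_jw_j)\delta_j
$$
satisfies $\|\mathcal E(x,\cdot)\|_{H^{-3/4}}\le C\epsilon^{1/8}e^{-17\mu|x|/16}$. Hence $\|\mathcal E\|_{\mathcal Y}\le C\epsilon^{1/8}$.

Dividing (10) by $\epsilon^2$ and using (5), we obtain the equivalent equation
$$
Tw+\sum_j\sigma_jr_j(A)\delta_j=-\mathcal E-\sum_j\sigma_jR_j\delta_j, \tag{11}
$$
where
$$
R_j=\tilde g_j(A+\sigma_jw_j)-\tilde g_j(A)-\sigma_jg_j'(A)w_j .
$$
Each $g_j'$ is uniformly continuous and $\|r_j'\|_\infty\le C\alpha$. Therefore $\|e_\nu R_j\|_{L^2}=o(\alpha)$ as $\alpha\to0$, uniformly on the ball.

Apply the solution operator of Lemma 4 to the right-hand side of (11). The resulting map sends the ball into a ball of radius $C\epsilon^{1/8}+o(\alpha)$. It thus preserves the ball, if we choose first $\alpha$ and then $\epsilon$ small.

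This map is weakly sequentially continuous. Indeed, weak convergence of $(w,r)$ implies locally uniform convergence of $w$, and hence of $N$. The right-hand sides of (11) then converge as distributions and are bounded in $\mathcal Y$, so they converge weakly. The ball is convex, weakly compact and weakly metrizable, and the Schauder–Tychonoff theorem gives a fixed point. Since $\alpha$ can be taken to tend to zero with $\epsilon$, we get $\epsilon^{-2}\varphi\to\varphi_0$.

We turn to regularity. We have $|N|\le C|\varphi|^{1/2}\le C\epsilon$, so elliptic estimates bound $\nabla\varphi$ uniformly. The function $\zeta$ vanishes near $z=0$, because $p>0$. It follows that $\zeta$, and with it $N(y,\varphi(x,y))$, is bounded in $C^{1/2}$ uniformly in $\epsilon$. Schauder estimates bound $\varphi$ in $C^{2,1/2}$. Interpolation with $\|\varphi\|_\infty=O(\epsilon^2)$ gives convergence to zero in $C^{2,\theta}$.

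For large $|y|$, equation (10) reads $\nabla^2\varphi=\tilde V\varphi$ with $\tilde V\ge V_*/2$. The maximum principle gives exponential decay in $y$. Together with $|\varphi|\le Ce^{-\mu|x|}$, this gives exponential decay in all directions. Local interpolation extends the decay to derivatives of order at most two.

It remains to verify (2). Near any point with $y\ne y_j$, formula (10) expresses $\Omega=Q(y)+N$ as a continuous function of $\Psi$. The same is true near a point with $y=y_j$, since such a point is inside an eye, where $s=y_j$. Thus locally $\Omega\nabla^\perp\Psi=\nabla^\perp\Gamma(\Psi)$ for some $C^1$ function $\Gamma$, and (2) holds.

Finally, $\sigma_j(\Psi-\Psi_0(y_j))$ is positive in the $j$th eye and tends to zero on its boundary and at infinity. Its regular level curves in the eye are therefore closed. ∎

## 4. Nonexistence of solitary Rossby waves

### 4.1. Waves without critical layers

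The first result is a nonlinear counterpart of [6, Lemma 2]. It assumes no smallness, decay or periodicity, and it allows jumps of the potential vorticity. We use the change of variables of Dubreil-Jacotin [17]. Related rigidity theorems for smooth flows are in [9, 10].

**Theorem 2.** *Let $\Psi$ solve (2), with $\nabla\Psi$ bounded and locally Lipschitz. If $\inf(\beta+Fc)(c-u)>0$, then $\Psi$ is independent of $x$.*

*Proof.* Note that $c-u=\Psi_y$. Equation (2) is invariant under $(\Psi,\gamma)\mapsto(-\Psi,-\gamma)$, so we may assume $\gamma>0$ and $\inf\Psi_y>0$.

Define $h$ on $\mathbb R^2$ by $\Psi(x,h(x,\xi))=\xi$. Then $\nabla h=(-\Psi_x,1)/\Psi_y$ stays in a compact convex subset of the upper half-plane. By (2), $\Omega=f(\xi)$ for some locally bounded $f$.

Let $\mathcal L(a_1,a_2)=(1+a_1^2)/(2a_2)$, so that $(\nabla\mathcal L)(\nabla h)=-(\Psi_x,\frac12|\nabla\Psi|^2)$. The chain rule gives
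$$
-\nabla\cdot\big[(\nabla\mathcal L)(\nabla h)\big]+\gamma h=f(\xi).
$$
The Hessian of $\mathcal L$ has positive trace and determinant $a_2^{-4}$, so $\mathcal L$ is convex. For any $l$, the bounded Lipschitz function $w=h(x+l,\xi)-h(x,\xi)$ therefore satisfies
$$
-\nabla\cdot(M\nabla w)+\gamma w=0,
$$
where $M$ is symmetric and $0\le M\le\Lambda$ for a constant $\Lambda$.

Test this equation with $w\omega^2$, where $\omega=e^{-a|(x,\xi)|}$. Completing the square gives
$$
\gamma\iint w^2\omega^2\le\iint w^2\,M\nabla\omega\cdot\nabla\omega\le\Lambda a^2\iint w^2\omega^2 .
$$
Taking $a$ small shows that $w=0$. ∎

**Remark 2.** Let $U$ be bounded and Lipschitz with $\inf U>-\beta/F$. This includes the kinked jets of [6]. By Theorem 2, every non-zonal travelling wave with $c<-\beta/F$ and bounded, locally Lipschitz velocity satisfies
$$
\sup|\varphi_y|\ge\inf U-c>\inf U+\beta/F .
$$
This excludes small waves at every order of an amplitude expansion. The linear problem in [6] is posed after removing the Dirac mass from $U''$, whereas (2) retains it.

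### 4.2. Speeds inside the continuum

Here the wave may be large and may contain closed streamlines, so the equation is under control only at high latitudes. We use a Carleman estimate with a linear weight, in the spirit of [18]. It is combined with the analyticity argument familiar from Rellich-type theorems [19]. In this subsection $\|\cdot\|$ is the $L^2$ norm in $x$.

**Lemma 6.** *Let $\kappa,\tau>0$. Let $w\in H^2(\mathbb R^2)$ vanish for all sufficiently negative $y$, and put $f=(\nabla^2+\kappa^2)w$. Suppose that $\int e^{\tau y}\|e^{\mu'|x|}f\|\,dy<\infty$ for some $\mu'>0$. Then for all $y$,*
$$
e^{\tau y}\|w_y\|\le M_\tau,\qquad e^{\tau y}\|w\|\le \frac{M_\tau}\tau,\qquad\text{where } M_\tau=\int e^{\tau y}\|f\|\,dy .
$$

*Proof.* Put $\lambda=\sqrt{k^2-\kappa^2}$ with ${\rm Re}\,\lambda\ge0$. Then $\hat w_{yy}-\lambda^2\hat w=\hat f$. The integrals
$$
\int\cosh(\lambda y)\hat f\,dy,\qquad\int\lambda^{-1}\sinh(\lambda y)\hat f\,dy
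$$
are analytic in $k$ near the real interval $I=\{k:{\rm Re}\,\lambda<\tau\}$. For almost every $|k|<\kappa$, $\lambda$ is imaginary and $\hat w(k,\cdot)\in H^2(\mathbb R)$, so both vanish by integration by parts. Hence both vanish on $I$, and $\int e^{\lambda y}\hat f\,dy=0$ there.

The functions $w_\pm=\hat w_y\pm\lambda\hat w$ are given by
$$
w_+=-\int_y^\infty e^{\lambda(y-y')}\hat f\,dy',\qquad w_-=\int_{-\infty}^ye^{\lambda(y'-y)}\hat f\,dy' .
$$
For $k\in I$, the second integral also equals $-\int_y^\infty e^{\lambda(y'-y)}\hat f\,dy'$. In every case we obtain $e^{\tau y}|w_\pm|\le\int e^{\tau y'}|\hat f|\,dy'$. Minkowski's inequality and Plancherel's theorem give the bound on $w_y$. Integration from $y=+\infty$ gives the bound on $w$. ∎

The next lemma continues a zero solution across critical latitudes. A related statement for smoother flows is proved in [10].

**Lemma 7.** *If $c$ is regular, no solitary wave vanishes in a half-plane $y\ge y_0$.*

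*Proof.* Suppose otherwise, and take $y_0$ minimal. The second derivatives of $\varphi$ are uniformly continuous and vanish on $y=y_0$. Hence $\varphi_y=o(y_0-y)$ as $y\uparrow y_0$, uniformly in $x$. Since $c$ is regular, $|\Psi_0'|\ge c_0(y_0-y)$ just below $y_0$, for some $c_0>0$.

So for small $d$, every streamline through a point with $y_0-d<y<y_0$ is a graph over $\mathbb R$. It stays in $y_0-2d<y<y_0$, and $\Psi_y\ne0$ along it. By (3), $|\varphi|\ge\frac12c_0(y_0-y)|s-y|$, and therefore
$$
|\nabla^2\varphi|\le C\,\frac{|\varphi|}{y_0-y},
$$
with $C$ independent of $d$.

Apply Lemma 6 with $\kappa=1$ to $w=\chi(y)\varphi$. Here $\chi$ is a cutoff equal to $0$ for $y\le y_0-d$ and to $1$ for $y\ge y_0-d/2$. Integrating the bound on $w_y$ from $y_0$ gives $e^{\tau y}\|w\|\le(y_0-y)M_\tau$ for $y<y_0$. Consequently
$$
M_\tau\le Cd\,M_\tau+C_d\,e^{\tau(y_0-d/2)} .
$$
Choose $d$ with $Cd\le1/2$ and let $\tau\to\infty$. We obtain $\varphi=0$ for $y>y_0-d/2$, contrary to minimality. ∎

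**Theorem 3.** *If $c\in\Sigma$ is regular, there is no solitary wave with speed $c$, of any amplitude.*

*Proof.* One of $V_\pm$ is negative. Using the symmetry $\Psi(x,y)\mapsto-\Psi(x,-y)$, we may assume $V_+=-\kappa^2<0$.

For large $y$ the streamlines are graphs, and (3) applies with $|s-y|\le1$. Since $Q'=V\Psi_0'$ and $V-V_+=O(e^{-by})$, there is $R$ such that
$$
|(\nabla^2+\kappa^2)\varphi|\le Ce^{-by}|\varphi|,\qquad y\ge R .
$$
Let $w=\chi(y)\varphi$, with $\chi=0$ for $y\le R$ and $\chi=1$ for $y\ge R+1$. Then $f=(\nabla^2+\kappa^2)w$ satisfies
$$
|f|\le Ce^{-by}|w|+Ce^{-\mu|x|}\mathbf 1_{[R,R+1]}(y). \tag{12}
$$

Suppose that $e^{\tau y}w\in L^2(\mathbb R^2)$, as is the case for $\tau=0$. Choose $\vartheta\in(0,1)$ with $\vartheta\tau<b/2$. Hölder's inequality gives
$$
\|e^{\vartheta\mu|x|/2}w\|\le\|w\|^{1-\vartheta}\,\|e^{\mu|x|/2}w\|^\vartheta\le C\|w\|^{1-\vartheta}.
$$
By (12), the hypothesis of Lemma 6 then holds with $\tau+b/2$ in place of $\tau$. Hence $e^{(\tau+b/4)y}w\in L^2$. By induction, Lemma 6 applies for every $\tau>0$.

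Lemma 6 and (12) now give
$$
M_\tau\le C\tau^{-1}M_\tau+Ce^{\tau(R+1)}.
$$
Letting $\tau\to\infty$ shows that $\varphi=0$ for $y>R+1$. This contradicts Lemma 7. ∎

### 4.3. Smooth waves with critical layers

We finally show that the exponent $1/2$ in Theorem 1 cannot be improved.

**Theorem 4.** *Let $c\in U(\mathbb R)\setminus\Sigma$ be regular, with $Q'(y_m)\ne0$. There is $\delta>0$ such that no solitary wave with speed $c$ and $\|\varphi\|_{C^2}<\delta$ has potential vorticity in $C^\theta_{\rm loc}$ for any $\theta>1/2$.*

*Proof.* Suppose that $\varphi$ is such a wave. After changing the signs of $\Psi$ and $\gamma$ and adding a constant, we may assume $\Psi_0(y_m)=0$ and $\Psi_0'>0$ on $(y_m,\infty)$. Then $\gamma>0$, since $V_+>0$.

Choose $d$ so that $\Psi_0''>0$ and $Q'\ne0$ for $|y-y_m|\le d$. For small $\delta$, we have $\Psi_{yy}>0$ in this strip and $\Psi_y>0$ above it. On $y\ge y_m-d$, the function $\Psi(x,\cdot)$ has a unique minimum $n(x)$, attained on a $C^1$ curve $y=Y(x)$. As $|x|\to\infty$, $n\to0$ and $Y\to y_m$.

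We claim that $n\equiv0$. If $n$ takes a value $t>0$, let $x_1$ be the first point at which it does. For $x<x_1$, the level set $\Psi=t$ in the strip consists of two graphs, which meet at $(x_1,Y(x_1))$. They come from latitudes $s_-<y_m<s_+$. Continuity of $\Omega$ gives $Q(s_-)=Q(s_+)$, which is impossible. Thus $n\le0$.

It follows that every $s>y_m$ labels a streamline $y=s+\eta(x,s)$ lying above $Y$ and defined for all $x$. On it, $\Omega=Q(s)$. If $n(x_0)<0$, then $\Psi(x_0,\cdot)$ has a simple zero $y_*>Y(x_0)$. Just above this zero,
$$
|\Omega(x_0,y)-\Omega(x_0,y_*)|=|Q(s)-Q(y_m)|\asymp\sqrt{y-y_*},
$$
which contradicts $\theta>1/2$. This proves the claim, and consequently $\nabla\Psi=0$ on $y=Y(x)$.

The displacement $\eta$ extends continuously to $s=y_m$, where it equals $Y-y_m$, and it tends to zero at infinity. If $\eta\not\equiv0$, it has a positive maximum or a negative minimum $a$ at some $(x_0,s_0)$. The function
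$$
\Theta=a\,[\Psi(x,y)-\Psi_0(y-a)]
$$
is nonnegative for $y\ge\max(Y(x),y_m+a)$ and vanishes at $P_0=(x_0,s_0+a)$. At that point,
$$
\nabla^2\Theta=a\,[Q(s_0)-\gamma(s_0+a)-\Psi_0''(s_0)]=-\gamma a^2<0 .
$$

If $s_0>y_m$, then $P_0$ is an interior minimum, which is a contradiction. If $s_0=y_m$, then $Y'(x_0)=0$, and differentiating $\Psi_x(x,Y(x))=0$ gives $\Theta_{xx}(P_0)=0$. Also $\Theta_y(P_0)=0$ and $\Theta\ge0$ directly above $P_0$, so $\Theta_{yy}(P_0)\ge0$. This is again a contradiction.

Hence $\eta\equiv0$. So $\varphi=0$ for $y\ge y_m$, which Lemma 7 forbids. ∎

The criterion announced in the introduction follows.

**Corollary 1.** *Fix $U$ and $F$. For all but countably many $\beta$ and almost every $c$, small solitary waves with speed $c$ exist if and only if $c\in U(\mathbb R)\setminus\Sigma$. When they exist, their potential vorticity can be taken in $C^{1/2}$, but not in $C^\theta_{\rm loc}$ with $\theta>1/2$.*

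*Proof.* Take $c$ as in Lemma 2. If $c\in\Sigma$, apply Theorem 3. If $c\in U(\mathbb R)\setminus\Sigma$, apply Theorems 1 and 4. Otherwise $\inf\gamma(c-U)>0$, and Theorem 2 shows that every solitary wave has $\sup|\varphi_y|\ge{\rm dist}(c,U(\mathbb R))>0$. ∎

## 5. Discussion

Small solitary Rossby waves on the unbounded plane require a mean flow that outruns the linear waves of the far field, and generically this is also sufficient. Under the assumptions of [6], with $U_\pm=\bar U$ and $U+\beta/F>0$, the condition is simply $\max U>\bar U$. The eastward jet may be arbitrarily weak, and it may satisfy the Rayleigh–Kuo stability condition. In the range $c<-\beta/F$ studied in [6], the predicted absence of small travelling waves is now proved for the full equation, by Theorem 2.

The waves of Theorem 1 have the familiar form ${\rm sech}^2(\mu x/2)\Phi_0(y)$ at leading order, but they are not KdV solitons. At a fixed speed, the width and the amplitude are independent parameters, with $\epsilon$ small in terms of $\mu$. Dispersion is balanced by the potential vorticity trapped in the eyes, which an expansion about a smooth normal mode does not capture.

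We have not treated irregular speeds, or existence at degenerate speeds. Theorem 3 uses exponential localization in $x$, so it leaves open the possibility of algebraically decaying waves inside the continuum. All our results concern travelling waves, and the stability of the waves of Theorem 1 remains open.
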